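\documentclass[10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{teor}{Theorem}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corol}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\K}{K\"{a}hler}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Scalar-flat K\"ahler metrics in every admissible class]
{Scalar-flat K\"ahler metrics in every admissible class on general blow ups
of ruled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On the blow up of the projective plane at $n\geq 10$ very general points,
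every \K\ class of zero total scalar curvature contains a scalar-flat \K\
metric, and every \K\ class of positive total scalar curvature contains a
\K\ metric of positive scalar curvature. The exceptional curves need not be
small. The same holds on general blow ups of irrational ruled surfaces. It
follows that a symplectic form $\omega$ on a closed four-manifold, with
$c_1\cdot[\omega]=0$ and $c_1$ not torsion, is always the \K\ form of a
scalar-flat \K\ metric.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact \K\ surface and $\Omega$ a \K\ class. Every \K\ metric
in $\Omega$ has total scalar curvature $4\pi\,c_1\cdot\Omega$. Hence $\Omega$
can contain a scalar-flat metric only if $c_1\cdot\Omega=0$, in which case we
call it {\em admissible}. If $c_1$ vanishes in real cohomology, every class is
admissible and Yau's theorem \cite{Y2} provides the metric. Otherwise a
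surface with an admissible class is rational or ruled \cite{Y1}, and
$c_1^2<0$ by the Hodge index theorem.

\medskip

Arezzo and Pacard \cite[Corollary 1.1]{AP} obtain scalar-flat \K\ metrics on
blow ups by gluing. Their construction starts from a known scalar-flat metric
and makes the exceptional curves very small. We prove that, on a general blow
up, {\em every} admissible class contains such a metric.

\begin{teor}\label{th:1}
Let $X$ be the blow up of $\PP^2$ at $n\geq 10$ very general points and let
$\Omega$ be any \K\ class on $X$.
\begin{itemize}
\item[(i)] If $c_1\cdot\Omega=0$, then $\Omega$ contains a unique scalar-flat
\K\ metric.
\item[(ii)] If $c_1\cdot\Omega>0$, then $\Omega$ contains a \K\ metric of
positive scalar curvature.
\end{itemize}
\end{teor}

Here ``very general'' means outside a countable union of proper subvarieties,
which does not depend on $\Omega$. The classes involved are explicit: a class
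with $c_1\cdot\Omega\geq0$ is \K\ exactly when it has positive square and is
positive on the $(-1)$-curves. For example (i) applies to
$nH-3(E_1+\dots+E_n)$, where $H$ is the class of a line and the $E_i$ are the
exceptional curves.

\medskip

We prove the same existence statements for irrational ruled surfaces. As a
result, admissibility is the only condition once the complex structure is
allowed to move slightly.

\begin{corol}\label{co:1}
Let $X$ be any compact \K\ surface and $\Omega$ an admissible class. Then $X$
has arbitrarily small deformations on which $\Omega$ is the class of a
scalar-flat \K\ metric.
\end{corol}

Since we control the class, we can also prescribe the \K\ form itself.

\begin{teor}\label{th:2}
Let $(M,\omega)$ be a closed connected symplectic four-manifold whose first
Chern class is not torsion. There exists an integrable complex structure
compatible with $\omega$ whose \K\ metric has zero (resp.\ positive) scalar
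curvature if and only if $c_1\cdot[\omega]$ is zero (resp.\ positive).
\end{teor}

This determines all \K\ forms of scalar-flat \K\ surfaces which are not
Ricci-flat. For these metrics it plays the part that the surjectivity of the
period map plays for $K3$ surfaces.

\medskip

None of these statements holds without its restrictions. A minimal ruled
surface $\PP(V)$ over a curve of genus at least $2$ can have an admissible
class when $V$ is not polystable, and it then has no scalar-flat \K\ metric
\cite{BdB}. So the deformation in Corollary~\ref{co:1} is needed. In
Theorem~\ref{th:1}~(ii) the scalar curvature cannot always be made constant,
because small blow ups with very unequal weights are unstable \cite{St}.
Finally, the Kodaira--Thurston manifold shows that torsion classes must be
excluded from Theorem~\ref{th:2}.

\medskip

We now state the conditions on $X$ which the proof uses. We write $K$ for the
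canonical class of $X$. A {\em rational curve} is an irreducible, possibly
singular, curve with normalization $\PP^1$. We assume one of the following.
\begin{itemize}
\item[(A)] $X$ is rational, and $K\cdot C\leq0$ for every rational curve
$C\subset X$.
\item[(B)] $X$ is the blow up of a $\PP^1$-bundle over a curve $B$ of genus
$g\geq1$ at $k\geq1$ points on distinct fibres, and every section of
$X\to B$ has non-negative self-intersection.
\end{itemize}
The results above all follow from the next one.

\begin{teor}\label{th:3}
If $X$ satisfies {\rm (A)} or {\rm (B)}, then every admissible \K\ class on
$X$ contains a scalar-flat \K\ metric.
\end{teor}

The proof uses no gluing. By a theorem of C.~Li \cite{Li1}, which rests on the
estimates of Chen--Cheng \cite{CC}, it suffices to bound the non-Archimedean
Mabuchi functional uniformly from below on a class of degenerations called
models. For irrational classes we use the extension of this theorem in the
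preprint of Mesquita-Piccione and Witt Nystr\"om \cite{MW}. Uniformity is
essential here: uniform K-stability characterizes existence \cite{Tr}, whereas
K-polystability in general does not \cite{JLiu}.

\medskip

The difficulty is to treat all degenerations at once. In Section~2 we
associate to a model a family of decompositions $\Omega=P_t+Z_t$ on a blow up
$Y$ of $X$, with $P_t$ nef and $Z_t$ effective. The Mabuchi functional is then
\[
2\int (K_Y+D_t)\cdot P_t\,dt ,
\]
where $D_t$ is the reduced divisor formed by the support of $Z_t$ and the
exceptional curves. The main observation, made in Section~3, is that the
integrand is non-negative under (A), for one of two reasons. If $Z_t$ contains
a curve of positive genus, then $K_Y+D_t$ is effective. If all curves in $Z_t$
are rational, then $K\cdot P_t=-K\cdot Z_t\geq0$ by admissibility, and the
remaining terms are non-negative. In Section~4, convexity in $t$ turns this
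into a uniform bound. Section~5 verifies (A) and (B) on general blow ups.
Section~6 contains the applications. There the metrics of positive scalar
curvature are obtained from the scalar-flat ones by the \K--Ricci flow.

\medskip

The classification of scalar-flat \K\ surfaces appears among Yau's problems
\cite{Y3}. LeBrun \cite{L} found explicit metrics with a circle action, and
LeBrun--Singer \cite{LS} studied their deformations and their relation with
parabolic stability. Kim, LeBrun and Pontecorvo \cite{KP}, \cite{KLP} showed
that every ruled surface has a scalar-flat blow up. Rollin--Singer \cite{RS}
found a scalar-flat blow up of $\PP^2$ at ten points, the least possible
number. Dervan \cite{De} proved that, when the automorphism groups are finite,
existence passes from one member of a polarized family to a very general one.
As far as we know, the classes previously reached on rational surfaces all
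come from perturbation arguments near a degenerate limit. The variational
extension of \cite{AP} by Boucksom--Jonsson--Trusiani \cite{BJT} likewise
requires small exceptional divisors. Metrics of positive scalar curvature on
small blow ups were constructed by Hitchin \cite{Hi} and Brown \cite{Br}, and
the set of classes containing such metrics is studied by Sha \cite{Sh}.

\medskip

Our results also give the list of underlying smooth manifolds. Most of its
entries were known from the works just cited.

\begin{corol}\label{co:2}
A closed connected four-manifold carries a scalar-flat \K\ metric which is not
Ricci-flat if and only if it is diffeomorphic to a rational or ruled surface
with $c_1^2<0$. In particular $(T^2\times S^2)\#\overline{\C\PP}{}^2$ carries
such a metric.
\end{corol}

\section{Models and Zariski decompositions}

In Sections 2 to 4, $X$ is a smooth projective rational or ruled surface, so
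that \K\ classes are the same as ample real divisor classes. We fix such a
class $\Omega$ with $K\cdot\Omega=0$ and set $V:=\Omega^2$. If $G$ is a prime
divisor on a smooth surface $Y$ mapping birationally onto $X$, its log
discrepancy is $A(G):=1+\ord_G K_{Y/X}$. We refer to \cite{La} for volumes and
Zariski decompositions.

\subsection{The existence criterion}

Let $\cX$ be a smooth projective threefold with a $\C^*$-equivariant
birational morphism onto $X\times\PP^1$, which is an isomorphism over
$\PP^1-\{0\}$. Let $p:\cX\to X$ be the projection and $z$ the coordinate on
$\PP^1$. Write the fibre over $0$ as $\cX_0=\sum_{l=0}^N b_lF_l$, where $F_0$
is the strict transform of $X\times\{0\}$.

\medskip

By \cite[Section 4]{BHJ}, for each $l\geq1$ there are a prime divisor $G_l$
over $X$ and a rational number $q_l>0$ such that
\begin{equation}\label{eq:gauss}
\ord_{F_l}\Big(\sum_\lambda u_\lambda z^\lambda\Big)
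=b_l\,\min_\lambda\big(q_l\ord_{G_l}(u_\lambda)+\lambda\big)
\end{equation}
for rational functions $u_\lambda$ on $X$, and such that
\begin{equation}\label{eq:klog}
K^{\log}:=K_{\cX/\PP^1}+\cX_{0,\rm red}-\cX_0
=p^*K+\sum_{l\geq1}b_l\,q_l\,A(G_l)\,F_l .
\end{equation}

\begin{defin}
A {\em model} of $(X,\Omega)$ is such a threefold $\cX$ together with a class
\[
\cL=p^*\Omega+\sum_{l=0}^N b_l\,c_l\,F_l,\qquad c_l>0 .
\]
This class is big. We set
\[
{\bf M}(\cL):=\frac13\,\frac{d}{ds}\Big|_{s=0}\vol(\cL+sK^{\log}),
\qquad
{\bf J}(\cL):=V\,\tau(\cL)-\frac13\vol(\cL),
\]
where $\tau(\cL):=\sup\{t: \cL-t\,\cX_0\ \mbox{is big}\}$.
\end{defin}

By \cite[Theorem A]{BFJ} the derivative exists, and ${\bf M}(\cL)$ is the
positive intersection product $\langle\cL^2\rangle\cdot K^{\log}$. Since the
average scalar curvature is zero, this is the non-Archimedean Mabuchi
functional of the model \cite[Theorem 1.1]{Li2}. The number $\tau(\cL)$ is the
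supremum of the associated non-Archimedean potential, so ${\bf J}$ is the
usual non-Archimedean $J$-functional. The condition $c_l>0$ is a
normalization, obtained by adding a multiple of $\cX_0$.

\begin{teor}\label{th:li}
Assume that there is $\delta>0$ such that
${\bf M}(\cL)\geq\delta\,{\bf J}(\cL)$ for all models of $(X,\Omega)$. Then
$\Omega$ contains a \K\ metric of constant, hence zero, scalar curvature.
\end{teor}

For rational $\Omega$ this is \cite[Theorem 1.10]{Li1}, restated in
\cite[Theorem 1.3]{Li2}. For arbitrary \K\ classes it is the main theorem of
\cite{MW}.

\subsection{Reduction to divisors on surfaces}

\begin{defin}
A {\em decomposition} of $\Omega$ consists of a birational morphism
$\rho:Y\to X$ from a smooth projective surface and an effective $\R$-divisor
$Z$ on $Y$ such that $P:=\rho^*\Omega-Z$ is nef and big.
\end{defin}

Given a decomposition, we set $\bar Z:=\rho_*Z$. Let $D$ be the reduced
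divisor on $Y$ formed by all the $\rho$-exceptional curves and the strict
transforms of the components of $\bar Z$. We define
\[
\mu(Z):=(K_Y+D)\cdot P,\qquad
\cE(Z):=\sum_{G\subset D}A(G)\,P\cdot G\ \geq 0 .
\]
Since $K_Y+D=\rho^*K+\sum_{G\subset D}A(G)\,G$ and $K\cdot\Omega=0$, we have
\begin{equation}\label{eq:mu}
\mu(Z)=\cE(Z)-K\cdot\bar Z .
\end{equation}
By the projection formula, these numbers do not change when $Z$ is pulled back
to a further blow up of $Y$.

\medskip

The next formula extends the slope formula of Ross--Thomas \cite{RT}. Formulas
of the same kind occur in the work of Dervan--Legendre \cite{DL},
Boucksom--Jonsson \cite{BJ} and, in the language of test curves, Xia
\cite{Xi}. We prove the version we need.

\begin{prop}\label{pr:formula}
Let $(\cX,\cL)$ be a model and $\tau=\tau(\cL)$. There are decompositions
$\rho^*\Omega=P_t+Z_t$ on a fixed surface $Y$, for $t\in[0,\tau)$, with the
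following properties. Each coefficient of $Z_t$ is a convex nondecreasing
function of $t$ which vanishes near $0$, and
\[
{\bf M}(\cL)=2\int_0^\tau\mu(Z_t)\,dt,\qquad
{\bf J}(\cL)=\int_0^\tau\big(V-P_t^2\big)\,dt .
\]
\end{prop}
{\bf Proof~:} Choose $\rho:Y\to X$ so that all the $G_l$ are curves on $Y$,
and set
\[
R_t:=\sum_G\Big(\max_{l\,:\,G_l=G}\frac{t-c_l}{q_l}\Big)_+\,G ,
\]
where $G$ runs over the distinct curves among the $G_l$. The coefficients of
$R_t$ are convex and nondecreasing in $t$, and vanish near $0$.

\medskip

{\bf Step 1} We claim that, for $0\leq a\leq c_0$,
\begin{equation}\label{eq:vol}
\vol(\cL-a\,\cX_0)=3\int_a^{c_0}\vol(\rho^*\Omega-R_t)\,dt .
\end{equation}
Both sides are continuous in $\Omega$, $a$ and the $c_l$, so we may assume
these are rational. Let $m$ be sufficiently divisible. A section of
$m(\cL-a\cX_0)$ is a finite sum $\sum_{\lambda\geq ma}u_\lambda z^{-\lambda}$
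with $u_\lambda\in H^0(X,m\Omega)$. By (\ref{eq:gauss}), the conditions along
$\cX_0$ say that each nonzero $u_\lambda$ satisfies $\lambda\leq mc_0$ and
$q_l\ord_{G_l}(u_\lambda)\geq\lambda-mc_l$ for all $l\geq1$. Therefore
\[
h^0\big(\cX,m(\cL-a\cX_0)\big)=\sum_{\lambda=ma}^{mc_0}
h^0\big(Y,\,m\rho^*\Omega-\lceil mR_{\lambda/m}\rceil\big).
\]
The summands decrease with $\lambda$. Multiplying by $6/m^3$ and comparing
with upper and lower Riemann sums gives (\ref{eq:vol}).

\medskip

If $0\leq t<t'$, convexity gives $R_t\leq (t/t')R_{t'}$. Thus
$\rho^*\Omega-R_t$ is big whenever $\rho^*\Omega-R_{t'}$ is pseudoeffective.
Together with (\ref{eq:vol}), this shows that $\tau\leq c_0$, that
$\rho^*\Omega-R_t$ is big for $t<\tau$, and that it is not pseudoeffective for
$\tau<t\leq c_0$.

\medskip

{\bf Step 2} For $t<\tau$ let $\rho^*\Omega-R_t=P_t+N_t$ be the Zariski
decomposition, and set $Z_t:=R_t+N_t$. By the minimality of the negative part,
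$Z_t$ is the smallest $\R$-divisor $Z\geq R_t$ for which $\rho^*\Omega-Z$ is
nef. For $t<t'$, the divisor $Z_{t'}$ satisfies these two conditions at time
$t$. Likewise $(1-\theta)Z_t+\theta Z_{t'}$ satisfies them at time
$(1-\theta)t+\theta t'$, for $\theta\in[0,1]$. So $Z_t$ is nondecreasing and
convex, and it vanishes when $R_t$ does. Since
$\vol(\rho^*\Omega-R_t)=P_t^2$, the formula for ${\bf J}$ follows from
(\ref{eq:vol}).

\medskip

{\bf Step 3} By (\ref{eq:klog}), the class $\cL+sK^{\log}$ is obtained from
$\cL$ by replacing $\Omega$ with $\Omega+sK$ and $c_l$ with $c_l+sq_lA(G_l)$
for $l\geq1$. The number $c_0$ is unchanged. Formula (\ref{eq:vol}) did not
use admissibility, so it applies to this class for small $s$. The coefficient
of $G$ in $R_t$ becomes
\[
\Big(\max_{l\,:\,G_l=G}\frac{t-c_l}{q_l}-sA(G)\Big)_+ .
\]
The volume on $Y$ is locally Lipschitz and vanishes off the pseudoeffective
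cone. At a big class with positive part $P$, its differential is intersection
with $2P$ \cite{BFJ}. The integrand in (\ref{eq:vol}) is therefore uniformly
Lipschitz in $s$, and differentiable at $s=0$ for all but finitely many $t$.
We get
\[
{\bf M}(\cL)=2\int_0^\tau P_t\cdot\Big(\rho^*K+
\sum_{G\subset\operatorname{Supp}R_t}A(G)\,G\Big)\,dt .
\]
Let $D_t$ be the reduced divisor attached to $Z_t$. It contains the support of
$R_t$, and it remains to see that $P_t\cdot G=0$ for its other components $G$.
This holds if $G$ is a component of $N_t$. Otherwise $G$ is exceptional and is
not a component of $Z_t$, so $0\leq P_t\cdot G=-Z_t\cdot G\leq0$.
\hfill $\Box$

\section{The geometry of the integrand}

We now estimate $\mu(Z)$ for an arbitrary decomposition. The constants depend
only on $(X,\Omega)$, and not on $Y$ or $Z$.

\subsection{Decompositions of small degree}

The first estimate is a form of the positivity of Tian's $\alpha$-invariant.

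\begin{lemma}\label{le:small}
There are $\eta,c>0$ such that $\mu(Z)\geq c\,(V-P^2)$ for every decomposition
with $\Omega\cdot\bar Z\leq\eta$.
\end{lemma}
{\bf Proof~:} Choose $\kappa>0$ such that $\kappa\Omega-K$ and
$\kappa\Omega-H_0$ are nef, where $H_0$ is very ample. Then the multiplicity
of a curve $C$ at any point is at most $\kappa\,\Omega\cdot C$. A divisor
whose multiplicities are all at most $1$ is log canonical
\cite[Proposition 9.5.13]{La}. Hence
\begin{equation}\label{eq:alpha}
\ord_G(W)\leq\kappa\,(\Omega\cdot W)\,A(G)
\end{equation}
for every effective $\R$-divisor $W$ on $X$ and every prime divisor $G$ over
$X$. We set $\eta:=\min\{V/2,\,1/(4\kappa^2)\}$ and $h:=\Omega\cdot\bar Z$.

\medskip

Assume first that $0<h\leq\eta$. The divisor $\rho^*\bar Z$ is supported on
$D$, so (\ref{eq:alpha}) gives $P\cdot\rho^*\bar Z\leq\kappa\,h\,\cE(Z)$. By
the Hodge index theorem,
\[
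P\cdot\rho^*\bar Z=h-\bar Z^2\geq h-\frac{h^2}{V}\geq\frac h2 .
\]
Thus $\cE(Z)\geq1/(2\kappa)$. Since
$K\cdot\bar Z\leq\kappa h\leq1/(4\kappa)$, formula (\ref{eq:mu}) gives
$\mu(Z)\geq1/(4\kappa)$.

\medskip

Assume next that $h=0$. Then $\bar Z=0$ and $\mu(Z)=\cE(Z)$. The big class $P$
contains an effective $\R$-divisor $W'$. Set $W:=\rho_*W'$, which has class
$\Omega$. The divisor $W'+Z-\rho^*W$ is exceptional and numerically trivial,
hence zero. So $Z\leq\rho^*W$, and (\ref{eq:alpha}) gives
\[
V-P^2=P\cdot Z\leq\kappa\,V\,\cE(Z).
\]
In both cases the estimate holds with $c=1/(4\kappa V)$. \hfill $\Box$

\subsection{Adjoint curves}

For the other decompositions we use adjunction. Let $q(X)$ be the
irregularity of $X$.

\begin{lemma}\label{le:adj}
If the geometric genera of the components of $\bar Z$ add up to more than
$q(X)$, then $\mu(Z)\geq0$.
\end{lemma}
{\bf Proof~:} After blowing up $Y$ further, we may assume that the strict
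transform $\Gamma$ of the support of $\bar Z$ is smooth. The exact sequence
\[
0\longrightarrow\mathcal O_Y(K_Y)\longrightarrow\mathcal O_Y(K_Y+\Gamma)
\longrightarrow\mathcal O_\Gamma(K_\Gamma)\longrightarrow0
\]
gives
\begin{equation}\label{eq:adj}
h^0(Y,K_Y+\Gamma)\geq h^0(\Gamma,K_\Gamma)-q(Y)>0 .
\end{equation}
Since $D\geq\Gamma$ and $P$ is nef, $\mu(Z)\geq(K_Y+\Gamma)\cdot P\geq0$.
\hfill $\Box$

\begin{prop}\label{pr:A}
If $X$ satisfies {\rm (A)}, then $\mu(Z)\geq0$ for every decomposition.
\end{prop}
{\bf Proof~:} Here $q(X)=0$. If some component of $\bar Z$ is not rational,
Lemma~\ref{le:adj} applies. If all are rational, then $K\cdot\bar Z\leq0$ by
(A), and we use (\ref{eq:mu}). \hfill $\Box$

\medskip

In case (B), let $f$ be the class of a fibre and $b:=\Omega\cdot f$. Each
singular fibre consists of two $(-1)$-curves. Let $e>0$ be the least area of
these $2k$ curves. A curve is {\em horizontal} if it is not contained in a
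fibre.

\begin{prop}\label{pr:B}
Assume that $X$ satisfies {\rm (B)}. If $\bar Z$ has exactly one horizontal
component and this component is a section, then its coefficient $a$ satisfies
$a\leq b$, and
\[
\mu(Z)\geq(g-1)(b-2a)+\frac e2 .
\]
For every other decomposition, $\mu(Z)\geq0$.
\end{prop}
{\bf Proof~:} If $\bar Z$ has no horizontal component, then
$K\cdot\bar Z\leq0$ and we use (\ref{eq:mu}).

\medskip

Suppose that the horizontal components have total degree at least $2$ over
$B$. By the Hurwitz formula their geometric genera add up to more than
$g=q(X)$, so that Lemma~\ref{le:adj} applies, with one exception. The
exception is when $g=1$ and there is a single horizontal component, whose
normalization $\Gamma$ is an \'etale cover of $B$ of degree $d\geq2$. We may
assume that $\Gamma$ is embedded in $Y$. Its preimage in the \'etale cover
$Y'=Y\times_B\Gamma$ consists of $d$ disjoint elliptic curves, while
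$q(Y')=1$. By (\ref{eq:adj}) on $Y'$, the pull back of $K_Y+\Gamma$ is
effective. So again $\mu(Z)\geq(K_Y+\Gamma)\cdot P\geq0$.

\medskip

There remains the case $\bar Z=aC+W$, with $C$ a section and $W$ contained in
fibres. We have $b-a=P\cdot\rho^*f\geq0$. Since $C$ is smooth,
$\ord_G(C)\leq A(G)$ for all $G$, and so $\cE(Z)\geq P\cdot\rho^*C$. Moreover
$K+C$ is non-positive on every component of a fibre. Therefore
\begin{equation}\label{eq:sec}
\mu(Z)\geq(K+C)\cdot(\Omega-aC-W)\geq\Omega\cdot C-(2g-2)\,a .
\end{equation}
In the $i$-th singular fibre, let $E_i$ be the component which meets $C$, and
let $e_i'$ be the area of the other one. The class
$\Omega-bC-\sum e_i'E_i$ is orthogonal to all components of fibres, so it
equals $\gamma f$ for some $\gamma\in\R$. Intersecting with $K+C$ and with
$C$, we find
\[
\Omega\cdot C=(2g-2)\,b-\gamma,\qquad
\Omega\cdot C=b\,C^2+\sum_ie_i'+\gamma .
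\]
Adding these identities and using $C^2\geq0$ gives
\begin{equation}\label{eq:par}
\Omega\cdot C=(g-1)\,b+\frac12\Big(b\,C^2+\sum_ie_i'\Big)
\geq(g-1)\,b+\frac e2 .
\end{equation}
With (\ref{eq:sec}), this is the desired estimate. \hfill $\Box$

\medskip

The quantity in parentheses in (\ref{eq:par}) is a parabolic slope of the kind
considered by LeBrun--Singer \cite{LS}.

\section{Scalar-flat \K\ metrics: the proof of Theorem~\ref{th:3}}

We verify the hypothesis of Theorem~\ref{th:li}. Fix a model, let $Z_t$ and
$P_t$ be given by Proposition~\ref{pr:formula}, and set
\[
\mu(t):=\mu(Z_t),\qquad j(t):=V-P_t^2,\qquad h(t):=\Omega\cdot\bar Z_t .
\]
The function $h$ is convex and nondecreasing on $[0,\tau)$, and vanishes near
$0$. Since $j(t)=(\rho^*\Omega+P_t)\cdot Z_t$, we have $0\leq h\leq j\leq V$.
With $\eta$ and $c$ as in Lemma~\ref{le:small}, we define
\[
t_*:=\sup\{t<\tau: h(t)\leq\eta\}.
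\]

{\bf Step 1} The interval $[0,t_*]$ carries a definite part of ${\bf J}$:
\begin{equation}\label{eq:J}
{\bf J}(\cL)\leq\Big(1+\frac{2V^2}{\eta^2}\Big)\int_0^{t_*}j\,dt .
\end{equation}
This is clear if $t_*=\tau$. Otherwise $h(t_*)=\eta$, and the right derivative
$s$ of $h$ at $t_*$ is positive. By convexity,
\[
h(t)\geq\eta+s\,(t-t_*)\qquad\mbox{on }[0,\tau).
\]
Since $h\leq V$, this gives $\tau-t_*\leq V/s$. Since $h(0)=0$, it also gives
$t_*\geq\eta/s$, and then $\int_0^{t_*}h\,dt\geq\eta^2/(2s)$. Hence
\[
\int_{t_*}^\tau j\,dt\leq\frac{V^2}{s}
\leq\frac{2V^2}{\eta^2}\int_0^{t_*}j\,dt ,
\]
which proves (\ref{eq:J}).

\medskip

{\bf Step 2} There is $c'>0$, independent of the model, such that
\begin{equation}\label{eq:M}
\int_0^\tau\mu\,dt\geq c'\int_0^{t_*}j\,dt .
\end{equation}
Lemma~\ref{le:small} gives $\mu\geq c\,j$ on $[0,t_*)$. In case (A) we also
have $\mu\geq0$ everywhere, by Proposition~\ref{pr:A}. So (\ref{eq:M}) holds
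with $c'=c$.

\medskip

In case (B), let $I$ be the set of $t$ for which the horizontal part of the
support of $\bar Z_t$ is a single section. Outside $I$ we have $\mu\geq0$, by
Proposition~\ref{pr:B}. If $I$ has measure zero we conclude as before.
Otherwise, since the supports increase with $t$, the set $I$ is an interval
with end points $0<t_0<t_1$, and the section is the same throughout $I$. Its
coefficient $a(t)$ is convex, vanishes for $t\leq t_0$, and is at most $b$ on
$I$. The mean of $a$ over $I$ is therefore at most $b/2$, and
Proposition~\ref{pr:B} gives
\[
\int_I\mu\,dt\geq\frac e2\,(t_1-t_0)\geq\frac{e}{2V}\int_I j\,dt .
\]
So (\ref{eq:M}) holds with $c'=\min\{c,\,e/(2V)\}$.

\medskip

Since ${\bf M}(\cL)=2\int_0^\tau\mu\,dt$, the two steps give
${\bf M}(\cL)\geq\delta\,{\bf J}(\cL)$ with $\delta>0$ independent of the
model. Theorem~\ref{th:3} now follows from Theorem~\ref{th:li}.
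\hfill $\Box$

\section{Curves and \K\ classes on general blow ups}

By a {\em general blow up} we mean a surface of one of the following types.
\begin{itemize}
\item[(a)] The blow up of $\PP^2$ at $n\geq10$ very general points.
\item[(b)] The blow up of $\PP(\mathcal V)$ at $k\geq1$ very general points,
where $\mathcal V$ is any stable bundle of rank $2$ on a curve $B$ of genus
$g\geq1$.
\end{itemize}
In both cases $K^2<0$. The configurations to be excluded are specified in the
proofs below, and they do not depend on a \K\ class. For type (a) the results
of this section are essentially known. The method of specializing the points
to a cubic goes back to Nagata \cite{Na}; see also \cite{Ha} and \cite{dF}.

\begin{lemma}\label{le:gen}
On a general blow up of type {\rm (a)}, every rational curve satisfies
$K\cdot C<0$. In particular {\rm (A)} holds. A general blow up of type
{\rm (b)} satisfies {\rm (B)}.
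\end{lemma}
{\bf Proof~:} Fix a nonzero class $\gamma=dH-\sum m_iE_i$ with
$K\cdot\gamma\geq0$. Consider the configurations of $n$ distinct points for
which $\gamma$ is the class of a stable map of genus $0$. They form a Zariski
closed set, because the relative space of stable maps is proper. There are
countably many classes $\gamma$, so it suffices to find one configuration for
which every rational curve has $K\cdot C<0$.

\medskip

Take points $p_1,\dots,p_n$ on a smooth cubic $\Gamma$ such that
$\mathcal O_\Gamma(1),p_1,\dots,p_n$ are linearly independent over $\Z$ in
$\operatorname{Pic}(\Gamma)$. The strict transform $\tilde\Gamma$ is
anticanonical and has genus $1$. So a rational curve $C$ satisfies
$-K\cdot C=\tilde\Gamma\cdot C\geq0$. Equality would mean that $C$ is disjoint
from $\tilde\Gamma$. Then $\mathcal O(C)$ would be trivial on $\tilde\Gamma$,
contrary to the choice of the points.

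\medskip

For type (b), we take the points on distinct fibres. By stability, a section
of $\PP(\mathcal V)$ has self-intersection $s\geq1$. Since $g\geq1$, its
normal bundle has at most $s$ independent sections. So the sections with
self-intersection $s$ form at most countably many families, each of dimension
at most $s$. The $(s+1)$-tuples of points lying on a member of one such family
form a set of dimension at most $2s+1<2(s+1)$. Hence a section passes through
at most $s$ of our very general points, and its strict transform has
non-negative self-intersection. \hfill $\Box$

\begin{prop}\label{pr:cone}
Let $X$ be a general blow up. Let $\Omega$ be a real class such that
$\Omega^2>0$, $K\cdot\Omega\leq0$, and $\Omega\cdot E>0$ for every
$(-1)$-curve $E$. Then $\Omega$ is \K.
\end{prop}
{\bf Proof~:} By the Nakai--Moishezon criterion for real classes
\cite[Theorem 2.3.18]{La}, we must show that $\Omega\cdot C>0$ for every
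irreducible curve $C$. The nef class $H$ in type (a), or $f$ in type (b), is a
sum of $(-1)$-curves and so pairs positively with $\Omega$. Thus $\Omega$ lies
in the same component of the cone $\{\alpha^2>0\}$ as the \K\ classes. By the
Hodge index theorem, a curve with $\Omega\cdot C\leq0$ has $C^2<0$.

\medskip

{\bf Type (a)} Suppose that such curves exist, and choose one, $C$, of least
degree $d=H\cdot C$. If its arithmetic genus $p_a(C)$ is $0$, then $C$ is a
$(-1)$-curve by Lemma~\ref{le:gen}, which is excluded. Otherwise Riemann--Roch
gives $h^0(K+C)\geq p_a(C)>0$. A divisor $W\in|K+C|$ has degree $d-3$, so
$\Omega$ is positive on all its components by the choice of $C$. But
$\Omega\cdot W\leq0$, and hence $W=0$. Thus $C\in|-K|$, which is impossible
because the points do not lie on a cubic.

\medskip

{\bf Type (b)} Write the singular fibres as $E_i+E_i'$, where $E_i$ is the
exceptional curve over the point $p_i$. For $I\subset\{1,\dots,k\}$, let $X_I$
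be the $\PP^1$-bundle obtained by contracting $E_i'$ for $i\in I$ and $E_i$
for $i\notin I$. By (B), $X_I$ has no section of negative self-intersection.
So it comes from a semistable bundle, and $-K_{X_I/B}$ is nef of square zero
\cite[Section 1.5.A]{La}. Let $N_I$ be the pull back of $-\frac12K_{X_I/B}$ to
$X$. Then $N_I\cdot f=1$ and $K\cdot N_I=2g-2$, and $N_I\cdot E_i$ equals $1$
for $i\in I$ and $0$ otherwise.

\medskip

Set $b=\Omega\cdot f$ and $w_i=\Omega\cdot E_i/b\in(0,1)$, and let
$\lambda_I=\prod_{i\in I}w_i\prod_{i\notin I}(1-w_i)>0$. The class
$\Omega-b\sum\lambda_IN_I$ is orthogonal to all components of fibres, so it is
a multiple of $f$. Intersecting with $K$, we obtain
\[
\Omega=b\sum_I\lambda_IN_I+\gamma f,\qquad
\gamma=(g-1)\,b-\tfrac12K\cdot\Omega\geq0 .
\]
Hence $\Omega$ is nef. If $\Omega\cdot C=0$, then $C$ is horizontal,
$\gamma=0$, $g=1$, and $N_I\cdot C=0$ for all $I$.

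\medskip

When $g=1$ we have $\PP(\mathcal V)=(B'\times\PP^1)/(\Z/2)^2$, where
$B'\to B$ is \'etale of degree $4$ and the group acts faithfully on $\PP^1$
\cite{At}. The condition $N_\emptyset\cdot C=0$ says that $C$ is the strict
transform of the image of some $B'\times\{w\}$. Since $C^2<0$, this image
passes through some $p_i$. As $p_i$ is general, $w$ has trivial stabilizer, so
the image is smooth and has degree $4$ over $B$. Thus $C\cdot E_i=1$ and
$C\cdot E_i'=3$. Since $N_{\{i\}}=N_\emptyset+\frac12(E_i'-E_i)$, we get
$N_{\{i\}}\cdot C=1$, a contradiction. \hfill $\Box$

\section{Applications, examples and comments}

{\bf Positive scalar curvature. Proof of Theorem~\ref{th:1}~:} The existence
statement in (i) follows from Theorem~\ref{th:3} and Lemma~\ref{le:gen}. The
metric is unique by \cite{BB}, since $X$ has no nonzero holomorphic vector
field. Part (ii) is contained in Proposition~\ref{pr:psc} below, for which we
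need a standard property of the \K--Ricci flow.

\begin{lemma}\label{le:flow}
Let $X$ be a compact \K\ surface with $K\neq0$ in $H^2(X,\R)$. Assume that
$\Omega_0$ contains a \K\ metric of non-negative scalar curvature, and that
$\Omega_0+TK$ is \K\ for some $T>0$. Then $\Omega_0+TK$ contains a \K\ metric
of positive scalar curvature.
\end{lemma}
{\bf Proof~:} Start the flow $\partial_t\omega=-\operatorname{Ric}(\omega)$ at
the given metric. The class at time $t$ is $\Omega_0+2\pi tK$, and the flow
exists as long as this class is \K\ \cite{TZ}. By convexity of the \K\ cone,
it exists on $[0,T/2\pi]$. With the usual normalizations, the scalar curvature
satisfies $\partial_t{\bf s}=\Delta{\bf s}+|\operatorname{Ric}|^2$. No metric
along the flow is Ricci-flat, so the strong maximum principle gives
${\bf s}>0$ for $t>0$. \hfill $\Box$

\begin{prop}\label{pr:psc}
On a general blow up, every \K\ class $\Omega$ with $K\cdot\Omega<0$ contains
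a \K\ metric of positive scalar curvature.
\end{prop}
{\bf Proof~:} Since $K^2<0$, the number $T:=K\cdot\Omega/K^2$ is positive. The
class $\Omega_0:=\Omega-TK$ satisfies
\[
K\cdot\Omega_0=0,\qquad \Omega_0^2=\Omega^2-T^2K^2>0,\qquad
\Omega_0\cdot E=\Omega\cdot E+T>0
\]
for every $(-1)$-curve $E$. By Proposition~\ref{pr:cone} it is an admissible
\K\ class, so it contains a scalar-flat metric by Theorem~\ref{th:3}. We
conclude with Lemma~\ref{le:flow}. \hfill $\Box$

\medskip

{\bf Minimal ruled surfaces~:} We recall the classical examples. Let $X$ be a
flat $\PP^1$-bundle with holonomy in $SO(3)$ over a curve of genus $g\geq1$.
It carries \K\ metrics which are locally products of a round metric and a
metric of constant curvature on the base. Scaling the two factors, we obtain
every class in the component of $\{\alpha^2>0\}$ which contains the \K\ cone.
These metrics have constant scalar curvature, whose sign is that of
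$c_1\cdot\Omega$. Both topological types of $S^2$-bundle occur for each
$g\geq1$. For $g\geq2$, the projectivization of every stable bundle is of this
form \cite{NS}.

\medskip

{\bf Deformations. Proof of Corollary~\ref{co:1}~:} If $c_1=0$ in real
cohomology, we apply \cite{Y2} on $X$ itself. Otherwise $K^2<0$, and $X$ is
obtained by $k\geq0$ successive blow ups from some $\PP(\mathcal V)$ over a
curve of genus $g$. Since $H^{2,0}(X)=0$, the class $\Omega$ remains \K\ under
small deformations.

\medskip

If $k=0$, then $g\geq2$ and $\mathcal V$ has arbitrarily small stable
deformations. The previous paragraph applies to them.

\medskip

If $k\geq1$, we may assume that $\mathcal V$ has odd degree, after an
elementary transformation at the first centre. A general small deformation of
$\mathcal V$ is then stable if $g\geq1$. If $g=0$, its projectivization is the
blow up of $\PP^2$ at one point. Consider the family of all $k$-fold iterated
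blow ups of the deformed surfaces. It contains $X$, and general blow ups form
a dense subset of its base. Theorem~\ref{th:3} applies to them.
\hfill $\Box$

\medskip

{\bf Symplectic four-manifolds. Proof of Theorem~\ref{th:2}~:} Necessity
follows from the formula for the total scalar curvature. For the converse we
use four known facts about closed symplectic four-manifolds.
\begin{itemize}
\item[(i)] If $c_1\cdot[\omega]>0$, the manifold is diffeomorphic to a
rational or ruled surface \cite{Liu}, \cite{OO}.
\item[(ii)] On such a manifold, any two symplectic forms are joined by a path
of symplectic forms, after one of them is pulled back by a diffeomorphism
\cite{LL}.
\item[(iii)] The set of classes represented by embedded symplectic spheres of
self-intersection $-1$ is constant along such a path \cite{Mc1}.
\item[(iv)] On a rational or ruled surface, cohomologous symplectic forms
which are joined by such a path are isotopic \cite{Mc2}.
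\end{itemize}

Assume that $c_1\cdot[\omega]\geq0$. Since $c_1$ is not torsion, a small
perturbation of $\omega$ makes this number positive. So $M$ is rational or
ruled by (i). We can therefore choose a complex surface $X$ diffeomorphic to
$M$ from the following list:
\begin{itemize}
\item[(1)] a general blow up;
\item[(2)] a flat $\PP^1$-bundle, with holonomy in $SO(3)$, over a curve of
genus $g\geq1$;
\item[(3)] a del Pezzo surface, or the blow up of $\PP^2$ at the base points
of a general pencil of cubics.
\end{itemize}
By (ii), we may identify $M$ with $X$ so that $\omega$ is joined to a \K\ form
by a path of symplectic forms. Then $c_1(\omega)=-K$, and $\Omega=[\omega]$
lies in the component of $\{\alpha^2>0\}$ which contains the \K\ cone. By
(iii), $\Omega$ is positive on all $(-1)$-curves. We claim that $\Omega$
contains a \K\ form $\omega'$ whose scalar curvature is zero or positive,
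according to the sign of $c_1\cdot\Omega$.

\medskip

In case (1), $\Omega$ is \K\ by Proposition~\ref{pr:cone}, and we apply
Theorem~\ref{th:3} or Proposition~\ref{pr:psc}. In case (2) we use the locally
product metrics.

\medskip

In case (3) the only curves of negative self-intersection are $(-1)$-curves,
so $\Omega$ is \K. Since $K^2\geq0$, the Hodge index theorem excludes
$c_1\cdot\Omega=0$. The class $-K$ is either ample or pulled back from an
ample class on $\PP^1$, so it contains a semipositive form. By \cite{Y2}, the
\K\ class $\Omega-K$ contains a metric of non-negative Ricci curvature.
Lemma~\ref{le:flow} then gives $\omega'$.

\medskip

Any two \K\ forms on $X$ are joined by a segment of \K\ forms. So (iv) gives a
diffeomorphism $\psi$ with $\psi^*\omega'=\omega$. The pull back of the
complex structure by $\psi$ has the required properties. \hfill $\Box$

\medskip

{\bf Proof of Corollary~\ref{co:2}~:} The Ricci form of a scalar-flat \K\
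metric is harmonic. If it is nonzero, then $c_1\neq0$ in real cohomology, and
the surface is rational or ruled with $c_1^2<0$. Conversely, such a surface is
diffeomorphic to a flat $\PP^1$-bundle over a curve of genus at least $2$, or
to a general blow up. The former has a locally product scalar-flat metric. On
the latter $K$ is not pseudoeffective, so some \K\ class has
$K\cdot\Omega<0$. The proof of Proposition~\ref{pr:psc} then produces a class
$\Omega_0$ containing a scalar-flat metric. \hfill $\Box$

\medskip

{\bf Equal weights and stability~:} On a general blow up of $\PP^2$, consider
\[
L=nH-3\,(E_1+\dots+E_n)=-3K+(n-9)H .
\]
We have $K\cdot L=0$ and $L^2=n(n-9)>0$, and $L\cdot E\geq3$ for every
$(-1)$-curve $E$. So $L$ is ample by Proposition~\ref{pr:cone}, and its class
contains a scalar-flat \K\ metric. For $n=10$, the volume of $L/10$ is one
tenth of that of $H$, so the blow ups are far from small. By Donaldson's
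theorem \cite{Do}, $(X,L)$ is asymptotically Chow stable. The same holds for
every admissible polarization of $X$.

\medskip

{\bf Other classes and other complex structures~:} By the openness theorem of
LeBrun--Simanca \cite{LSim}, on a general blow up of $\PP^2$ a neighbourhood
of the whole set of admissible classes consists of classes with constant
scalar curvature metrics, of both signs. We do not determine how far this
region extends. Nor do we decide which admissible classes contain scalar-flat
metrics on the special surfaces that violate (A) or (B). For a rational
surface, Theorem~\ref{th:3} shows that an obstruction can occur only in the
presence of a rational curve with $K\cdot C>0$.

\begin{thebibliography}{99}

\bibitem{AP} C. Arezzo and F. Pacard, {\em Blowing up and desingularizing
constant scalar curvature K\"ahler manifolds}, Acta Math. 196 (2006).

\bibitem{At} M. F. Atiyah, {\em Vector bundles over an elliptic curve}, Proc.
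London Math. Soc. 7 (1957).

\bibitem{BB} R. Berman and B. Berndtsson, {\em Convexity of the K-energy on
the space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer.
Math. Soc. 30 (2017).

\bibitem{BFJ} S. Boucksom, C. Favre and M. Jonsson, {\em Differentiability of
volumes of divisors and a problem of Teissier}, J. Algebraic Geom. 18 (2009).

\bibitem{BHJ} S. Boucksom, T. Hisamoto and M. Jonsson, {\em Uniform
K-stability, Duistermaat--Heckman measures and singularities of pairs}, Ann.
Inst. Fourier 67 (2017).

\bibitem{BJ} S. Boucksom and M. Jonsson, {\em A non-Archimedean approach to
K-stability, II: divisorial stability and openness}, J. Reine Angew. Math. 805
(2023).

\bibitem{BJT} S. Boucksom, M. Jonsson and A. Trusiani, {\em Weighted extremal
K\"ahler metrics on resolutions of singularities}, arXiv:2412.06096.

\bibitem{Br} G. Brown, {\em The sign of scalar curvature on K\"ahler blowups},
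arXiv preprint (2024).

\bibitem{BdB} D. Burns and P. de Bartolomeis, {\em Stability of vector bundles
and extremal metrics}, Invent. Math. 92 (1988).

\bibitem{CC} X. X. Chen and J. Cheng, {\em On the constant scalar curvature
K\"ahler metrics I, II}, J. Amer. Math. Soc. 34 (2021).

\bibitem{dF} T. de Fernex, {\em Negative curves on very general blow-ups of
$\PP^2$}, in: Projective varieties with unexpected properties, de Gruyter
(2005).

\bibitem{De} R. Dervan, {\em The constant scalar curvature K\"ahler condition
is very general}, arXiv preprint (2025).

\bibitem{DL} R. Dervan and E. Legendre, {\em Valuative stability of polarised
varieties}, Math. Ann. 385 (2023).

\bibitem{Do} S. K. Donaldson, {\em Scalar curvature and projective embeddings
I}, J. Differential Geom. 59 (2001).

\bibitem{Ha} B. Harbourne, {\em Complete linear systems on rational surfaces},
Trans. Amer. Math. Soc. 289 (1985).

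\bibitem{Hi} N. Hitchin, {\em On the curvature of rational surfaces}, Proc.
Sympos. Pure Math. 27, Part 2 (1975).

\bibitem{KLP} J. Kim, C. LeBrun and M. Pontecorvo, {\em Scalar-flat K\"ahler
surfaces of all genera}, J. Reine Angew. Math. 486 (1997).

\bibitem{KP} J. Kim and M. Pontecorvo, {\em A new method of constructing
scalar-flat K\"ahler surfaces}, J. Differential Geom. 41 (1995).

\bibitem{La} R. Lazarsfeld, {\em Positivity in algebraic geometry I, II},
Springer (2004).

\bibitem{L} C. LeBrun, {\em Scalar-flat K\"ahler metrics on blown-up ruled
surfaces}, J. Reine Angew. Math. 420 (1991).

\bibitem{LSim} C. LeBrun and S. Simanca, {\em Extremal K\"ahler metrics and
complex deformation theory}, Geom. Funct. Anal. 4 (1994).

\bibitem{LS} C. LeBrun and M. Singer, {\em Existence and deformation theory
for scalar-flat K\"ahler metrics on compact complex surfaces}, Invent. Math.
112 (1993).

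\bibitem{Li1} C. Li, {\em Geodesic rays and stability in the cscK problem},
Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem{Li2} C. Li, {\em K-stability and Fujita approximation}, Springer
Proc. Math. Stat. 409 (2023); arXiv:2102.09457.

\bibitem{LL} T.-J. Li and A.-K. Liu, {\em Symplectic structure on ruled
surfaces and a generalized adjunction formula}, Math. Res. Lett. 2 (1995).

\bibitem{Liu} A.-K. Liu, {\em Some new applications of general wall crossing
formula, Gompf's conjecture and its applications}, Math. Res. Lett. 3 (1996).

\bibitem{JLiu} J. Liu, {\em Disproof of the Yau--Tian--Donaldson conjecture},
arXiv:2608.19301.

\bibitem{Mc1} D. McDuff, {\em The structure of rational and ruled symplectic
$4$-manifolds}, J. Amer. Math. Soc. 3 (1990).

\bibitem{Mc2} D. McDuff, {\em From symplectic deformation to isotopy}, in:
Topics in symplectic $4$-manifolds, International Press (1998).

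\bibitem{MW} P. Mesquita-Piccione and D. Witt Nystr\"om, {\em A transcendental
non-Archimedean Calabi--Yau theorem with applications to the cscK problem},
arXiv preprint (2025).

\bibitem{Na} M. Nagata, {\em On rational surfaces II}, Mem. Coll. Sci. Univ.
Kyoto Ser. A Math. 33 (1960).

\bibitem{NS} M. S. Narasimhan and C. S. Seshadri, {\em Stable and unitary
vector bundles on a compact Riemann surface}, Ann. of Math. 82 (1965).

\bibitem{OO} H. Ohta and K. Ono, {\em Notes on symplectic $4$-manifolds with
$b_2^+=1$, II}, Internat. J. Math. 7 (1996).

\bibitem{RS} Y. Rollin and M. Singer, {\em Non-minimal scalar-flat K\"ahler
surfaces and parabolic stability}, Invent. Math. 162 (2005).

\bibitem{RT} J. Ross and R. Thomas, {\em An obstruction to the existence of
constant scalar curvature K\"ahler metrics}, J. Differential Geom. 72 (2006).

\bibitem{Sh} Z. Sha, {\em Positive scalar curvature K\"ahler cones on compact
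complex surfaces}, arXiv:2609.27870.

\bibitem{St} J. Stoppa, {\em Unstable blowups}, J. Algebraic Geom. 19 (2010).

\bibitem{TZ} G. Tian and Z. Zhang, {\em On the K\"ahler--Ricci flow on
projective manifolds of general type}, Chinese Ann. Math. Ser. B 27 (2006).

\bibitem{Tr} A. Trusiani, {\em A solution to the Yau--Tian--Donaldson
conjecture through special Fujita approximations}, arXiv:2605.30063.

\bibitem{Xi} M. Xia, {\em Pluripotential-theoretic stability thresholds}, Int.
Math. Res. Not. (2023).

\bibitem{Y1} S.-T. Yau, {\em On the curvature of compact Hermitian manifolds},
Invent. Math. 25 (1974).

\bibitem{Y2} S.-T. Yau, {\em On the Ricci curvature of a compact K\"ahler
manifold and the complex Monge--Amp\`ere equation I}, Comm. Pure Appl. Math.
31 (1978).

\bibitem{Y3} S.-T. Yau, {\em Problem section}, in: Seminar on differential
geometry, Ann. of Math. Stud. 102 (1982).

\end{thebibliography}

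\end{document}
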